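\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\titleformat{\section}[hang]{\scshape\large\bfseries\filcenter}{\S\thesection}{4pt}{}
\titleformat{\subsection}[hang]{\scshape\bfseries}{\thesubsection.}{4pt}{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\ex}{\mathop{\mathbb{E}}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\chap}[1]{\bigskip\begin{center}{\large\bfseries\scshape #1}\end{center}}

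\begin{document}

\begin{center}{\Large\bfseries\scshape Quasipolynomial inverse theory for all uniformity norms in groups of bounded exponent}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be a finite abelian group of exponent $m$ and let $f : G \to \mathbb{D}$ satisfy $\|f\|_{\U^k} \geq c$. We prove that there is a polynomial $P : G \to \T$ of degree at most $k-1$ with
\[\Big|\ex_{x \in G} f(x) \e(-P(x))\Big| \geq \exp\big(-(2 + \log c^{-1})^{O_{m,k}(1)}\big).\]
No relation between $m$ and $k$ is assumed. This gives quasipolynomial bounds in the inverse theorem of Jamneshan, Shalom and Tao, and extends Mili\'cevi\'c's theorem for $\U^4((\Z/2^d\Z)^n)$ to all orders and all exponents. We also show that a polynomial whose phase has large top-order norm is a function of polylogarithmically many polynomials of lower degree.

The central result is that any $r$ polynomials of bounded degree are a linear section of polynomials on words, over an alphabet of rank $r^{O(1)}$, with the same small sections. For polynomials on words, qualitative statements yield polynomial bounds, and the obstruction to symmetrizing a multilinear form lies in the torsion of a free quasi-Lie ring.
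\end{abstract}

\section{Introduction}

The following norms were introduced by Gowers~\cite{Gowers} in order to count arithmetic progressions.

\begin{defin}
For a function $f$ on a finite abelian group $G$, put $\partial_a f(x) = f(x+a)\overline{f(x)}$. The \emph{uniformity norm} of order $k$ is given by
\[\|f\|_{\U^k}^{2^k} = \ex_{x, a_1, \dots, a_k \in G} \partial_{a_1} \dots \partial_{a_k} f(x).\]
\end{defin}

Write $\T = \mathbb{R}/\Z$, $\e(t) = \exp(2\pi i t)$ and $\mathbb{D}$ for the closed unit disk. A map $P$ between abelian groups is a \emph{polynomial of degree at most $j$} if it is killed by any $j+1$ of the operators $\Delta_a P(x) = P(x+a) - P(x)$. Correlation with the phase of a polynomial of degree $k-1$ forces a function to have large $\U^k$ norm. The inverse problem asks for a converse, with good bounds.

\medskip\noindent\textbf{Brief history.} For $G = \mathbb{F}_p^n$, the converse is due to Bergelson, Tao and Ziegler~\cite{BTZ, TZ1} when $p \geq k$, and to Tao and Ziegler~\cite{TZ2} in general. Groups such as $(\Z/4\Z)^n$ took much longer. Jamneshan, Shalom and Tao~\cite{JST1} first obtained polynomials of some bounded degree, and asked whether degree $k-1$ suffices. Candela, Gonz\'alez-S\'anchez and Szegedy~\cite{CGS1} obtained projections of polynomials of degree $k-1$ from a larger group. The question was answered affirmatively in~\cite{JST2}. For unbounded exponent one needs nilsequences, and the corresponding conjecture of Jamneshan and Tao was recently proved in~\cite{CGS2}. These results are qualitative.

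\medskip\noindent\textbf{Quantitative inverse theorems.} For cyclic groups, Leng, Sah and Sawhney~\cite{LSS} proved quasipolynomial bounds for all $k$. For $\mathbb{F}_p^n$ with $p \geq k$, the first bounds for all $k$ are due to Gowers and Mili\'cevi\'c~\cite{GM}, and Mili\'cevi\'c~\cite{MilUk} made them quasipolynomial. For $\U^4(\mathbb{F}_p^n)$, a polynomial bound appears in~\cite{PolyU4}. Small orders in low characteristic were treated in~\cite{Tidor, MilU56}. Beyond vector spaces, Mili\'cevi\'c~\cite{MilGen} proved quasipolynomial inverse theorems for the $\U^4$ norm in groups of order coprime to 6 and in $(\Z/2^d\Z)^n$. The latter is the starting point of this paper.

\medskip\noindent\textbf{New results.} Our main result covers every order and every bounded exponent.

\begin{theorem}[Inverse theorem in bounded exponent]\label{main}
Let $G$ be a finite abelian group of exponent dividing $m$ and let $f : G \to \mathbb{D}$ satisfy $\|f\|_{\U^k} \geq c$. Then there is a polynomial $P : G \to \T$ of degree at most $k-1$ such that
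\[\Big|\ex_{x \in G} f(x)\e(-P(x))\Big| \geq \exp\big(-(2+\log c^{-1})^{O_{m,k}(1)}\big).\]
\end{theorem}

For polynomial phases we prove an exact statement. For vector spaces, results of this kind go back to~\cite{GTpoly, KL, TZ2}.

\begin{theorem}[Rank theorem]\label{rank}
Let $G$ have exponent dividing $m$ and let $P : G \to \T$ be a polynomial of degree at most $D$ with $\|\e(P)\|_{\U^D} \geq c$. Then $P$ is a function of at most $(2+\log c^{-1})^{O_{m,D}(1)}$ polynomials $G \to \T$ of degree at most $D-1$.
\end{theorem}

We do not obtain polynomial bounds, and we do not treat groups of unbounded exponent.

\subsection{Spreadable polynomials}

Think of an element of $W^N$ as a word over the alphabet $W$. A \emph{spreadable polynomial} is a function on words of all lengths which is a polynomial of bounded degree on each $W^N$ and does not change when a zero letter is deleted. An example is $\sum_{i < j} \phi(x_i)\psi(x_j)$, where $\phi(0) = \psi(0) = 0$.

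Our central result, Theorem~\ref{model}, says that any $r$ polynomials on a group of bounded prime power exponent can be obtained, by a linear substitution, from spreadable polynomials over an alphabet of rank $(r+u)^{O(1)}$. Moreover, the spreadable polynomials have no restrictions to groups of rank at most $u$ other than those of the original ones.

The point is that the spreadable polynomials of a given degree have only $(\operatorname{rank} W)^{O(1)}$ generators. Hence a qualitative statement, in the limit of long words, comes with a polynomial bound for free. We use the qualitative theorem of~\cite{JST2} once, in this way, and its constants do not enter our bounds.

Theorem~\ref{model} is in the spirit of the universality of high-rank tensors of Kazhdan and Ziegler~\cite{KZ}. As in the weak regularity lemma of Moshkovitz and Woodruff~\cite{MW}, the bounds are polynomial because each degree is processed only once.

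\subsection{Proof overview and paper organization}

Let $k = d+1$. The proof of Theorem~\ref{main} has four steps.

\begin{itemize}
\item[\textbf{Step 1.}] We extend the structure theorem for Freiman multihomomorphisms~\cite{MilUk} to bounded exponent. It gives a $d$-linear form $\alpha$ that correlates with the derivatives of $f$. The argument of Green and Tao~\cite{GTU3} shows that $\alpha$ is approximately symmetric.
\item[\textbf{Step 2.}] We cannot divide by $d!$, and approximately symmetric forms can be far from symmetric ones~\cite{MilSym}. We pass to a spreadable model and to a group of larger exponent. There the only obstruction comes from brackets $[\xi,\xi]$ in a free quasi-Lie ring. It vanishes unless both $d$ and the exponent are even.
\item[\textbf{Step 3.}] In the remaining case we apply the induction hypothesis to the derivatives of $f$. This shows that $\alpha$ is close to a form invariant under $S_2 \times S_{d-2}$, which removes the obstruction.
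\item[\textbf{Step 4.}] We integrate $\alpha$ on the larger group and return to $G$ by a polynomial section, as in~\cite{CGS1}. This raises the degree, and Theorem~\ref{rank} brings it back to $d$.
\end{itemize}

Chapter 1 contains the tools and Step 1. Chapter 2 develops spreadable models, proves Theorem~\ref{rank} and carries out Step 2. Chapter 3 completes the proof.

\chap{Chapter 1: Preliminaries and Tools}

\noindent\textbf{General notation.} The \emph{rank} of a finite abelian group is its least number of generators. Implicit constants may depend on the exponent and on all degrees and orders. There is a parameter $L \geq 2$, which will be $2 + \log c^{-1}$. We write $X \gtrsim 1$ for $X \geq \exp(-L^{O(1)})$. A set is \emph{dense} if its density is $\gtrsim 1$, and a rank is \emph{small} if it is at most $L^{O(1)}$. This notation is only used in arguments with $O(1)$ steps.

A \emph{form} of order $d$ is a map $\alpha : V_1 \times \dots \times V_d \to \T$ that is additive in each variable. We write $\bias \alpha = \ex \e(\alpha)$, and $\alpha^\sigma$ for $\alpha$ with its variables permuted by $\sigma$. The bias equals the probability that $\alpha(x_1, \dots, x_{d-1}, \cdot)$ vanishes identically.

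To \emph{pass to a cover} of $(\Z/m\Z)^n$ is to pull everything back to $(\Z/m'\Z)^n$, where $m' = O(1)$ is a multiple of $m$ with the same prime factors. This does not change averages.

\section{Polynomials and multilinear forms}

Let $\Pol_j(V)$ be the group of polynomials $V \to \T$ of degree at most $j$ that vanish at $0$. For $P \in \Pol_j(V)$, the map $\D^jP(h_1, \dots, h_j) = \Delta_{h_1}\dots\Delta_{h_j}P$ is a symmetric form, and its bias is $\|\e(P)\|_{\U^j}^{2^j}$.

\begin{fact}\label{polyfacts}
\begin{itemize}
\item[(i)] The degree of a composition is at most the product of the degrees.
\item[(ii)] A non-zero polynomial of degree at most $j$ is non-zero on at least a $2^{-j-1}$ proportion of its domain.
\item[(iii)] If $mV = 0$ and $P \in \Pol_j(V)$, then $m^jP = 0$, and $P$ is a sum of polynomials on the Sylow subgroups of $V$.
\item[(iv)] Any map from a $p$-group of bounded order to a $p$-group of bounded exponent has bounded degree. Any surjective homomorphism between groups of bounded exponent has a section of bounded degree.
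\item[(v)] Let $V = \bigoplus_a V_a$, and let $\pi_S$ be the projection to the summands indexed by $S$. Each $P \in \Pol_j(V)$ is the sum of its \emph{components} $P_S = \sum_{S' \subseteq S} (-1)^{|S \setminus S'|} P\pi_{S'}$, and $P_S = 0$ when $|S| > j$. Hence $P = \sum_{|S| \leq j} c_S P\pi_S$, with integers $c_S$ depending only on $j$ and the index set. Also $\log |\Pol_j(V)| = O((1+\operatorname{rank} V)^j)$.
\item[(vi)] If $S$ is a symmetric form of order $d$ on $(\Z/m\Z)^n$, then $P(x) = \sum_{|a| = d} S(e^a)\prod_i\binom{x_i}{a_i}$ is a polynomial on $(\Z/m^{d+1}\Z)^n$ with $\D^dP = S$. Here $e^a$ lists each basis vector $e_i$ exactly $a_i$ times.
\end{itemize}
\end{fact}

These facts are standard; for (i) and (iv) see~\cite{AM}. For (ii), express the value at a fixed point through the other vertices of a random $(j+1)$-cube. For (iii), note that $m\D^jP = 0$, and that a polynomial between groups of coprime orders is constant. The section in (iv) lifts each cyclic coordinate separately. In (v), $P_S$ is an $|S|$-fold derivative. Part (vi) follows from Pascal's rule.

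\medskip\noindent\textbf{Twisted norms.} Given homomorphisms $\iota_i : V_i \to X$, a form $\alpha$ of order $d \geq 2$ and a function $g : X \to \mathbb{C}$, put
\[\N(g, \alpha) = \ex_{x \in X,\, h_i \in V_i} \partial_{\iota_1 h_1}\dots\partial_{\iota_d h_d} g(x)\, \e(-\alpha(h)).\]
Unless stated otherwise, the $\iota_i$ are identity maps. Note that $\N(1, \alpha) = \bias \alpha$.

A form on groups of exponent dividing $m$ has \emph{partition rank} at most $r$ if it is a sum of $r$ terms $a(x_I)b(x_{I^c})/m'$. Here $m' \mid m$, the set $I \subset [d]$ is proper and non-empty, and $a, b$ are multiadditive maps to $\Z/m'\Z$. We call $a/m'$ and $b/m'$ the \emph{factors}.

\begin{lemma}\label{box}
\begin{itemize}
\item[(i)] $g \mapsto \N(g, \alpha)^{2^{-d}}$ is a seminorm.
\item[(ii)] If each $b_i(x,y)$ is $\mathbb{D}$-valued and independent of $y_i$, then
\[\ex_x\Big|\ex_y g\Big(x + \sum_i \iota_i y_i\Big)\e(-\alpha(y))\prod_i b_i(x,y)\Big| \leq \N(g, \alpha)^{2^{-d}}.\]
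\item[(iii)] If $|g| \leq 1$ and $\beta$ has partition rank at most $r$, then $\N(g, \alpha + \beta) \geq (m^{-r}\N(g, \alpha))^{2^d}$. In particular, $\bias \beta \geq m^{-2^dr}$.
\item[(iv)] If $|g| \leq 1$ and $\alpha'$ is the restriction of $\alpha$ to a product of subgroups of the $V_i$, then $\N(g, \alpha') \geq \N(g, \alpha)^{2^d}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F_x(y) = g(x + \sum_i \iota_i y_i)\e(-\alpha(y))$. Expanding the box norm gives $\N(g,\alpha) = \ex_x \|F_x\|_\square^{2^d}$. So (i) and (ii) are the triangle and Gowers--Cauchy--Schwarz inequalities for the box norm.

The expression averaged in the definition of $\N(g, \alpha)$ is $F_x(h)$ times functions that each omit a variable. For (iii), write $\e(-\alpha) = \e(-\alpha-\beta)\e(\beta)$, expand each term of $\beta$ by
\[\e(ab/m') = \frac{1}{m'}\sum_{\lambda, \mu \in \Z/m'\Z}\e\big((\lambda a + \mu b - \lambda\mu)/m'\big),\]
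and apply (ii). For (iv), split the average over $h$ into cosets and apply (ii) on each.
\end{proof}

\begin{lemma}\label{prank}
A form of order $d \geq 2$ with $\bias\alpha \gtrsim 1$ has small partition rank.
\end{lemma}

\begin{proof}
For $\mathbb{F}_p$-vector spaces, this is the theorem of Janzer~\cite{Janzer} and Mili\'cevi\'c~\cite{MilRank}; the bound is now known to be linear~\cite{CY}. Forms split over the Sylow subgroups, so let $m = p^e$. Write each $V_i$ as a direct sum of free $\Z/p^s\Z$-modules, $s \leq e$. This splits $\alpha$ into $O(1)$ forms, each of bias $\gtrsim 1$ by Lemma~\ref{box}(iv). Each of them factors through a product of free $\Z/p^s\Z$-modules for a single $s$.

For such a form, we use induction on the least $t \leq s$ with $p^t\alpha = 0$. The form $p^{t-1}\alpha$ factors through vector spaces and has bias at least $\bias\alpha$. Hence it is a small sum $\sum_i a_ib_i/p$. Lift the coefficients of $a_i$ and $b_i$ to $\Z/p^t\Z$. Then $\alpha - \sum_i a_ib_i/p^t$ is killed by $p^{t-1}$, and has bias $\gtrsim 1$ by Lemma~\ref{box}(iii).
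\end{proof}

The next two arguments are due to Green and Tao~\cite{GTU3} and to Gowers~\cite{Gowers}, respectively.

\begin{lemma}\label{symm}
If $f : V \to \mathbb{D}$ and $\N(f, \alpha) \gtrsim 1$, then $\alpha - \alpha^\sigma$ has small partition rank for every $\sigma \in S_d$.
\end{lemma}

\begin{proof}
By Lemma~\ref{prank}, it suffices to show that $\bias(\alpha - \alpha^\sigma) \geq \N(f,\alpha)^8$ for transpositions $\sigma$. Fixing the other variables and using convexity, we may assume that $d = 2$. Let $\delta = \N(f, \alpha)$. Fixing $x$ gives $\mathbb{D}$-valued functions $u,v,w$ with $|\ex_{a,b} u(a)v(b)w(a+b)\e(-\alpha(a,b))| \geq \delta$.

Apply the Cauchy--Schwarz inequality to duplicate $b$, substitute $a = z - b - b'$, and fix $z$. Then $\e(\alpha(b',b) - \alpha(b,b'))$ has correlation at least $\delta^2$ with a function of $b$ times a function of $b'$. Now use Lemma~\ref{box}(ii).
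\end{proof}

\begin{lemma}\label{quad}
Let $g : V \to \mathbb{D}$, and let $\chi_h : V \to \T$ be maps indexed by $h \in H \subseteq V$. If $\ex_h 1_H(h)|\ex_x \partial_hg(x)\e(-\chi_h(x))| \geq \delta$, then
\[\ex_{h,a,b} 1(h, h+a, h+b, h+a+b \in H)\Big|\ex_x \e\big(\chi_h(x) - \chi_{h+b}(x) - \chi_{h+a}(x-a) + \chi_{h+a+b}(x-a)\big)\Big| \geq \delta^4.\]
\end{lemma}

\begin{proof}
For suitable phases $\theta(h)$, the function $(x,y) \mapsto 1_H(y-x)\e(\theta(y-x) - \chi_{y-x}(x))$ has correlation at least $\delta$ with $\overline{g(y)}g(x)$. So its box norm is at least $\delta$. Expand the box norm at the points $x, x-a$ and $y = x+h$, $y + b$.
\end{proof}

\section{Freiman multihomomorphisms in bounded exponent}

A map on a subset of $V^k$ is a \emph{Freiman multihomomorphism} if it respects all additive quadruples on each \emph{line}, that is, on each set obtained by fixing all coordinates but one. We quote two results.

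\begin{theorem}[Mili\'cevi\'c~\cite{MilUk}]\label{multi}
Let $V$ and $H$ be finite-dimensional vector spaces over $\mathbb{F}_p$, for any prime $p$. A Freiman multihomomorphism from a dense subset of $V^k$ to $H$ agrees with a multiaffine map $V^k \to H$ on a dense subset of its domain.
\end{theorem}

\begin{theorem}[Sanders~\cite{Sanders}; for (ii) see Theorem 17 in~\cite{MilBog}]\label{sanders}
Let $V$ and $H$ be finite abelian groups.
\begin{itemize}
\item[(i)] If $X \subseteq V$ is dense, then $2X - 2X$ contains a dense symmetric proper coset progression of small rank.
\item[(ii)] If a map from a subset of $V$ to $H$ respects a dense set of additive quadruples, then it agrees, on a dense subset of its domain, with a Freiman homomorphism on a proper coset progression of small rank.
\end{itemize}
\end{theorem}

\begin{lemma}\label{affine}
Let $V = (\Z/m\Z)^n$. In Theorem~\ref{sanders}(i), the set $2X-2X$ contains a direct summand of $V$ whose complement has small rank. In Theorem~\ref{sanders}(ii), the map agrees on a dense set with an affine map $V \to H$.
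\end{lemma}

\begin{proof}
A proper coset progression of rank $\rho$ is a union of at most $m^\rho$ cosets of its subgroup $V_0$. So $V_0$ is dense. By the Smith normal form, $V_0$ contains a direct summand $V_1$ whose complement has rank at most $\log_2|V/V_0|$. This proves the first claim. For the second, the Freiman homomorphism is affine on each coset of $V_1$ in its domain. Choose the best coset and extend using a projection onto $V_1$.
\end{proof}

\begin{proposition}\label{multim}
Theorem~\ref{multi} holds for $V = (\Z/m\Z)^n$ and any finite abelian group $H$ with $mH = 0$.
\end{proposition}

\begin{proof}
Let $\phi : A \to H$ be the given map. Suppose first that $pH = 0$ for a prime $p \mid m$. Apply Lemma~\ref{affine} on all dense lines, in each direction in turn. After shrinking $A$, we may assume that on every line $\phi$ is the restriction of an affine map. Such a map factors through $\bar V = V/pV$.

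Choose independent uniformly random set-theoretic sections $s_1, \dots, s_k : \bar V \to V$. Call $x \in V^k$ \emph{anchored} if $A$ contains all $2^k$ points whose $i$th coordinate is $x_i$ or $s_i(\bar x_i)$. The box inequality in each coset of $(pV)^k$ shows that the expected density of anchored points is at least $(|A|/|V|^k)^{2^k}$. Fix sections attaining this.

Changing one coordinate at a time, we see that $\phi(x) = \bar\phi(\bar x)$ for anchored $x$, where $\bar\phi(y) = \phi(s_1(y_1), \dots, s_k(y_k))$. The set of $y \in \bar V^k$ whose fibre contains a dense set of anchored points is dense, and $\bar\phi$ is a Freiman multihomomorphism on it. Theorem~\ref{multi} finishes this case.

In general, let $p$ divide the exponent of $H$, and apply the first case to $\phi$ modulo $pH$. Since $V$ is free, the resulting multiaffine map lifts to $H$. After subtracting the lift, $\phi$ takes values in $pH$ on a dense set. Use induction on the exponent of $H$.
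\end{proof}

\begin{proposition}\label{findalpha}
Let $V = (\Z/m\Z)^n$, $d \geq 2$, and let $f : V \to \mathbb{D}$ satisfy $\|f\|_{\U^{d+1}} \gtrsim 1$. Then $\N(f, \alpha) \gtrsim 1$ for some form $\alpha$ of order $d$.
\end{proposition}

\begin{proof}
For a dense set of $h \in V^{d-1}$, the function $\partial_{h_1}\dots\partial_{h_{d-1}}f$ has a Fourier coefficient of size $\gtrsim 1$ at some $\phi(h) \in \hat V$. By Lemma~\ref{quad}, $\phi$ respects a dense set of quadruples on each dense line of any subset of its domain. Applying Lemma~\ref{affine} in each direction in turn, we make $\phi$ a Freiman multihomomorphism on a dense set. Proposition~\ref{multim} gives a multiaffine map $\Phi$ with
\[\ex_{x, h, h_d} \partial_{h_1}\dots\partial_{h_d}f(x)\e(-\Phi(h)(h_d)) = \ex_h \big|(\partial_{h_1}\dots\partial_{h_{d-1}}f)^\wedge(\Phi(h))\big|^2 \gtrsim 1.\]
Now $\Phi(h)(h_d)$ is a form $\alpha$ plus terms that each omit a variable. Apply Lemma~\ref{box}(ii).
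\end{proof}

\chap{Chapter 2: Spreadable models}

In this chapter $q$ is a power of a prime $p$. Unless stated otherwise, $U$, $V$ and $W$ are finite abelian groups of exponent dividing $q$.

\section{Spreadable polynomials}

We need to handle polynomials in several variables, some of which range over torsion subgroups. A \emph{type} of degree $j$, size $r$ and arity $a$ is an assignment
\[F(V) = \prod_{i=1}^r \Pol_j(\Hom(U_i, V)),\]
where the $U_i$ are fixed groups of rank at most $a$. Taking $U_i = (\Z/q\Z)^a$ gives polynomials on $V^a$. An element $z \in F(V)$ is a \emph{system} on $V$.

A homomorphism $B : U \to V$, not necessarily injective, gives a \emph{restriction} $zB \in F(U)$ by composition. The map $B \mapsto zB$ is a polynomial of degree at most $j$. Fact~\ref{polyfacts}(v) applies to systems, for any direct sum decomposition of $V$.

\begin{defin}
A \emph{spreadable system} over $W$ is a sequence $z^{(N)} \in F(W^N)$, $N \geq 0$, such that the restriction of $z^{(N)}$ to any $N'$ of the $N$ positions, taken in increasing order, is $z^{(N')}$.
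\end{defin}

By Fact~\ref{polyfacts}(v), a spreadable system is freely determined by the top components $\zeta_l$ of $z^{(l)}$ for $l \leq j$. Indeed, $z^{(N)}$ is the sum over $S \subseteq [N]$ of $\zeta_{|S|}$ evaluated at the positions in $S$. This has two consequences. First, the group of spreadable polynomials of degree at most $j$ is finite and has $(2+\operatorname{rank}W)^{O(1)}$ generators. Second, by Ramsey's theorem, any system on $W^N$ agrees with a spreadable one on some $M$ positions, provided $N$ is large enough in terms of $M$, $W$ and the type.

We regard spreadable polynomials as functions on words. Write $w \sim_j w'$ if all spreadable polynomials of degree at most $j$ agree on $w$ and $w'$.

\begin{lemma}\label{context}
Let $P$ be spreadable of degree at most $j+1$ and let $a, b$ be words. Then $x \mapsto P(axb) - P(x)$ is a constant plus a spreadable polynomial of degree at most $j$. Consequently, the classes of $\sim_j$ form a finite group under concatenation.
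\end{lemma}

\begin{proof}
The function in question is a derivative of $P$ evaluated at $(0,x,0)$, and it is unchanged by deleting zeros of $x$. This proves the first claim. It implies that $\sim_j$ is a congruence. By induction on $j$, it also implies that $ax \sim_j ax'$ forces $x \sim_j x'$. A finite monoid with cancellation is a group.
\end{proof}

We use the following theorem only in the next proof.

\begin{theorem}[Jamneshan, Shalom and Tao~\cite{JST2}]\label{jst}
For all $m, k$ and $c > 0$ there is $c' > 0$ with the following property. If $G$ has exponent dividing $m$, and $f : G \to \mathbb{D}$ has $\|f\|_{\U^k} \geq c$, then $|\ex f\e(-Q)| \geq c'$ for some polynomial $Q : G \to \T$ of degree at most $k-1$.
\end{theorem}

\begin{lemma}[Dichotomy]\label{dich}
Let $P$ be a spreadable polynomial of degree at most $D$ that is not constant on the classes of $\sim_{D-1}$. Then $|\ex \e(P^{(N)})|$ decays exponentially in $N$, and $\inf_N \|\e(P^{(N)})\|_{\U^D} = 0$.
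\end{lemma}

\begin{proof}
Take $w \sim_{D-1} w'$ with $\theta = P(w) - P(w') \neq 0$. Padding with zeros, assume that both words have length $\ell$. Let $S$ be spreadable of degree at most $D-1$. By Lemma~\ref{context}, replacing a subword $w'$ by $w$ always changes $P - S$ by $\theta$. Cut a random word into slots of length $\ell$. Condition on the set of slots that contain $w$ or $w'$, and on all the other letters. This gives
\begin{equation}\label{toggle}
\big|\ex \e(P^{(N)} - S^{(N)})\big| \leq \Big(1 - |W|^{-\ell}\big(2 - |1 + \e(\theta)|\big)\Big)^{\lfloor N/\ell\rfloor},
\end{equation}
which proves the first claim.

Suppose that the infimum is positive. We prove the following statement for $i = D-1, \dots, 0$. \emph{There is $c_i > 0$ such that, for arbitrarily large $N$, we have $|\ex_{W^N} \e(P - S - Q)| \geq c_i$ for some spreadable $S$ of degree at most $D-1$ and some polynomial $Q$ of degree at most $i$.} For $i = D-1$ this is Theorem~\ref{jst}. For $i = 0$ it contradicts~\eqref{toggle}.

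Assume the statement for some $i \geq 1$, and fix $M$. Let $M'$ be large enough for Ramsey's theorem to give $M$ positions. Let $K$ be much larger, and take $N \geq KM'$. Put $g = \e(P - S - Q)$. Split the first $KM'$ positions into $K$ consecutive windows, and let $g_t$ be the conditional expectation of $g$ given the first $t$ windows. Martingale differences are orthogonal, so $\|g_t - g_{t-1}\|_{L^2} \leq K^{-1/2}$ for some $t$.

In the $t$th window, choose a set $I$ of $M$ positions such that $Q - Q(0)$ is spreadable on $W^I$. Let $v$ be uniform in $W^I$ and zero in the rest of this window. Let $a$ and $b$ be uniform before and after the window. Then
\[\big|\ex g(a,v,b) - \ex g\big| = \big|\ex (g_t - g_{t-1})(a,v)\big| \leq |W|^{M'}K^{-1/2} \leq c_i/2.\]
Fix $a$ and $b$ with $|\ex_v g(a,v,b)| \geq c_i/2$. By Lemma~\ref{context}, $(P-S)(a,v,b)$ is $P(v)$ plus a constant and a spreadable polynomial of degree at most $D-1$. Also, $Q(a,v,b) - Q(0,v,0)$ has degree at most $i-1$ in $v$. This proves the statement for $i-1$, with words of length $M$.
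\end{proof}

\section{Existence of models and the rank theorem}

For a system $z$ on $V$, let $\Res_U(z) = \{zB : B \in \Hom(U,V)\}$.

\begin{defin}
A \emph{$u$-model} of $z$ is a spreadable system $z_0$ of the same type such that
\begin{itemize}
\item $z = z_0^{(N)}A$ for some $N$ and some homomorphism $A : V \to W^N$, and
\item $\Res_U(z_0^{(N')}) \subseteq \Res_U(z)$ for all $N'$ and all $U$ of rank at most $u$.
\end{itemize}
\end{defin}

A $u$-model inherits every identity that can be checked on subgroups of rank at most $u$. Thus, when $u = O(1)$ is large enough, it inherits multiadditivity, symmetries and partition rank decompositions whose factors belong to the system. When we speak of a \emph{model}, we mean such a choice of $u$.

\begin{theorem}[Spreadable models]\label{model}
A system of degree $j$, size $r$ and arity $a$ has a $u$-model over a group $W$ of rank $(2 + r + a + u)^{O_{q,j}(1)}$.
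\end{theorem}

We first show that linear equations can be solved inside models.

\begin{lemma}\label{solve}
Let $F, F'$ be types of degree $j$, with $F'$ of arity $a' \geq 1$. Let $\lambda : F \to F'$ be a family of homomorphisms that commutes with restrictions. Suppose that $z \in F(V)$ and $\lambda z = \Gamma(y)$, meaning that each entry of $\lambda z$ is a pointwise function of entries of a system $y$. If $y_0$ is a $(j+2)a'$-model of $y$, then $\Gamma(y_0) = \lambda z_1$ for some spreadable $z_1$.
\end{lemma}

\begin{proof}
Let $U$ have rank at most $(j+2)a'$ and let $B : U \to W^N$. Then $y_0B = yB'$ for some $B'$, so $\Gamma(y_0)B = \lambda(zB') \in \lambda F(U)$. Any $j+2$ points in the domain of an entry of $\Gamma(y_0)$ factor through such a $U$. Hence the entries have degree at most $j$, and $\Gamma(y_0^{(N)}) \in F'(W^N)$.

Decompose $W^N$ into cyclic groups. By Fact~\ref{polyfacts}(v), $\Gamma(y_0^{(N)})$ is an integer combination of pull-backs of its restrictions to summands of rank at most $j$. So it lies in $\lambda F(W^N)$. For each $l \leq j$, choose a preimage of $\Gamma(y_0^{(l)})$ and take its top component with respect to the $l$ positions. These components define $z_1$, because $\lambda$ commutes with taking components.
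\end{proof}

\begin{proof}[Proof of Theorems~\ref{rank} and~\ref{model}]
By Fact~\ref{polyfacts}(iii), it suffices to prove Theorem~\ref{rank} for exponent $q$ and $P(0) = 0$. We prove both theorems together, by induction on the degree. Theorem~\ref{model} in degree 0 and Theorem~\ref{rank} in degree 1 are trivial.

\medskip\noindent\textbf{Models in degree $D-1$ give the rank theorem in degree $D$.} By Lemma~\ref{prank}, the form $\D^DP$ has small partition rank $r$. Let $y$ be the system of its factors, which has degree $D-1$, and write $\D^DP = \Gamma(y)$. Take a model $y_0$ over a group $W$ of small rank, with $y = y_0A$.

Lemma~\ref{solve}, with $\lambda = \D^D$, gives a spreadable $P_0$ with $\D^DP_0 = \Gamma(y_0)$. This form has partition rank at most $r$ on every $W^N$. So $\|\e(P_0^{(N)})\|_{\U^D} \geq q^{-r}$ for all $N$. By Lemma~\ref{dich}, $P_0$ is a function of the spreadable polynomials of degree at most $D-1$, and these have $L^{O(1)}$ generators. Finally, $\D^D(P - P_0A) = 0$, so $P - P_0A$ is one further polynomial of degree at most $D-1$.

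\medskip\noindent\textbf{The rank theorem in degree $j$ and models in degree $j-1$ give models in degree $j$.} Let $z \in F(V)$ and let $U$ range over the groups of rank at most $u$. There are at most $(u+1)^{O(1)}$ of them, up to isomorphism. Put $M = 2 + \max_U\log_2|F(U)|$, which is $(2+r+a+u)^{O(1)}$. Let $\mu_U$ be the distribution of $zB$ for uniformly random $B \in \Hom(U,V)$.

The indicator of a point of $F(U)$, viewed as a map to $\Z/p\Z$, is a product of at most $M$ functions of single cyclic coordinates. So it has degree $O(M)$. By Fact~\ref{polyfacts}(i) and (ii), all non-zero values of $\mu_U$ are at least some $\theta = 2^{-O(M)}$.

Call a character $\chi$ of $F(U)$ \emph{biased} if $|\ex_B \e(\chi(zB))| \geq \theta/3$. For each $U$, choose at most $M$ biased characters that generate the same group as all of them. For each chosen $\chi$, and each $z' \in F(V')$, let $\lambda_\chi z'$ be the polynomial $B \mapsto \chi(z'B)$ on $\Hom(U, V')$. Let $\lambda = (\lambda_\chi)_\chi$, and let $K(V') \leq F(V')$ be its kernel.

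Every biased character vanishes on $K(U)$. By Fourier inversion, $|\mu_U(t+\kappa) - \mu_U(t)| \leq 2\theta/3$ for $t \in F(U)$ and $\kappa \in K(U)$. Since $\Res_U(z)$ is the support of $\mu_U$, we conclude that
\begin{equation}\label{invariant}
\Res_U(z) + K(U) = \Res_U(z).
\end{equation}

Each $\e(\lambda_\chi z)$ has $\U^j$ norm at least $\theta/3$. Theorem~\ref{rank} gives a system $y$, of degree $j-1$, arity $u$ and size $(Mu)^{O(1)}$, with $\lambda z = \Gamma(y)$. Take a $(j+2)u$-model $y_0$ of $y$ over a group $W_1$, with $y = y_0A_1$. Lemma~\ref{solve} gives a spreadable $z_1$ with $\lambda z_1 = \Gamma(y_0)$. Then $z - z_1A_1 \in K(V)$.

It remains to absorb this difference. Let $\kappa_i \in K(U'_i)$ list generators of the groups $K(U')$, for all $U'$ of rank at most $j$. There are $(2+r+a)^{O(1)}$ of them. Put $W_2 = \bigoplus_i U_i'$ and $\kappa = \sum_i \kappa_i\pi_i \in K(W_2)$. Let $z_2$ be the spreadable system obtained by summing $\kappa$ over all positions.

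By Fact~\ref{polyfacts}(v), every element of $K(V)$ is a sum of systems $\kappa_iB$ with $B : V \to U_i'$. Minus signs are not needed, as the groups are finite. Giving each summand its own position, we obtain $z - z_1A_1 = z_2A_2$ for some $A_2 : V \to W_2^N$.

Let $z_0 = z_1 + z_2$, over $W = W_1 \oplus W_2$. After padding with zeros, $z = z_0(A_1, A_2)$. Given $B : U \to W^{N'}$ with first coordinate $B_1$, choose $B'$ with $y_0B_1 = yB'$. Then
\[\lambda(z_0B) = \Gamma(y_0B_1) = \Gamma(yB') = \lambda(zB').\]
So $z_0B \in zB' + K(U)$, and $z_0B \in \Res_U(z)$ by~\eqref{invariant}.
\end{proof}

\section{Approximately symmetric forms}

We now describe spreadable forms explicitly. Pulling back along a surjection $\Z^w \to W$, we work over the alphabet $\Z^w$. We call the $w$ basis vectors \emph{colours}.

Let $I \subseteq [d]$ be a set of variables. A \emph{block} is a non-empty subset of $I$ with a colour assigned to each element. A \emph{pattern} on $I$ is a sequence of blocks that partition $I$, and its \emph{length} is the number of blocks. A tuple of basis vectors of $(\Z^w)^N$ has a pattern: the variables at the same position form a block, and the blocks are ordered by position. Thus a spreadable form in the variables $I$ is the same thing as a function on patterns. We extend it linearly to integer combinations of patterns.

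Let $M_\omega$ be the integer-valued form given by the indicator of the pattern $\omega$. For forms $a, b$ on complementary sets $J$ and $I \setminus J$, we have
\[(ab)(\omega) = a(\omega|_J)\,b(\omega|_{I \setminus J}).\]
A form is \emph{decomposable} if it is a linear combination of such products, with $a, b$ integer-valued and $J \neq \emptyset, I$. A combination of patterns is \emph{primitive} if it is killed by all these products. Let $\mathcal{P}(I)$ be the group of primitive elements.

A pattern on $I$ is \emph{Lyndon} if its first block contains $\min I$. The following is a multilinear version of Radford's theorem; see~\cite{Reut}.

\begin{lemma}\label{lyndon}
\begin{itemize}
\item[(i)] The products of forms $M_\omega$, over Lyndon patterns whose supports partition $I$, are a basis of the integer-valued forms. Hence $\mathcal{P}(I)$ is a direct summand, and a primitive element is freely determined by its coefficients at Lyndon patterns. A form with values in $q^{-1}\Z/\Z$ that kills $\mathcal{P}(I)$ is decomposable, with $O(w^d)$ terms and coefficients in $q^{-1}\Z/\Z$.
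\item[(ii)] Let $\xi \in \mathcal{P}(I)$ and $\eta \in \mathcal{P}(J)$, with $I, J$ disjoint. The concatenation $\xi\eta$ is killed by every product whose split of the variables is not $\{I, J\}$. Moreover, $[\xi,\eta] = \xi\eta - \eta\xi$ is primitive.
\item[(iii)] Let $\mathcal{P}_l \leq \mathcal{P}(I)$ consist of the elements supported on patterns of length at least $l$. Taking the part of length $l$ identifies $\mathcal{P}_l/\mathcal{P}_{l+1}$ with the span of the Lie monomials in $l$ blocks that partition $I$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Cut a pattern $\omega$ before each block whose minimum is smaller than all earlier minima. This is a bijection between patterns and sets of Lyndon patterns whose supports partition $I$. The product of the corresponding forms is $M_\omega$, plus the other shuffles of the pieces, plus shorter patterns. At the first place where another shuffle departs from $\omega$, it starts a later piece. So its sequence of block minima is lexicographically smaller. Hence the products are unitriangular with respect to the $M_\omega$, and form a basis. Those with at least two factors span the decomposable forms, and the remaining claims follow.

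(ii) Suppose that the split of $ab$ divides $I$. For a fixed pattern $\omega'$ on $J$, the map $\omega \mapsto (ab)(\omega\omega')$ is a proper product on $I$, so it kills $\xi$. The same holds for $J$. If the split is $\{I,J\}$, then $ab$ takes the same value at $\xi\eta$ and $\eta\xi$.

(iii) By (i), each single block is the shortest part of a primitive element. By (ii), so is each Lie monomial. A left-normed bracket that starts with the block containing $\min I$ involves exactly one Lyndon pattern. So the Lie monomials realize all choices of Lyndon coefficients of length $l$. By unitriangularity, these coefficients determine an element of $\mathcal{P}_l/\mathcal{P}_{l+1}$.
\end{proof}

Fix a partition of $[d]$, and let $\Sigma \leq S_d$ be the group of permutations that preserve each part. Write $\mathcal{P} = \mathcal{P}([d])$, and $\mathcal{P}_\Sigma$ for its coinvariants. A \emph{square} is an element $[\xi, \tau\xi]$, where $\tau \in \Sigma$ is an involution exchanging a set $I$ with its complement, and $\xi \in \mathcal{P}(I)$. Squares exist only when all parts have even size. Since $\tau$ negates $[\xi,\tau\xi]$, squares are killed by 2 in $\mathcal{P}_\Sigma$.

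\begin{lemma}\label{torsion}
The torsion subgroup of $\mathcal{P}_\Sigma$ is generated by squares.
\end{lemma}

\begin{proof}
Two patterns lie in the same $\Sigma$-orbit exactly when their corresponding blocks do. By Lemma~\ref{lyndon}(iii), $(\mathcal{P}_l/\mathcal{P}_{l+1})_\Sigma$ is therefore a homogeneous component of the free \emph{quasi-Lie ring} on the orbits of blocks. This is the free ring whose bracket is antisymmetric and satisfies the Jacobi identity; see Levine~\cite{Levine}.

In this ring $[[v,v],v'] = 0$, and $[v,v]$ is additive in $v$. So the elements $[v,v]$, for monomials $v$, span an ideal. The quotient is the free Lie ring, which is torsion-free~\cite{Reut}. Thus the torsion is spanned by the elements $[v,v]$. Each of them is the image of the shortest part of a square.

Let $t \in \mathcal{P}_l$ be torsion in $\mathcal{P}_\Sigma$. Taking coinvariants is exact over $\mathbb{Q}$, so $t$ is torsion in $(\mathcal{P}_l)_\Sigma$, and hence in $(\mathcal{P}_l/\mathcal{P}_{l+1})_\Sigma$. After subtracting squares, $t$ is equivalent to an element of $\mathcal{P}_{l+1}$, which is again torsion in $\mathcal{P}_\Sigma$. Continue until $l > d$.
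\end{proof}

\begin{proposition}\label{spreadsym}
Let $\alpha$ be a spreadable form with values in $q^{-1}\Z/\Z$, such that $\alpha - \alpha^\sigma$ is decomposable for all $\sigma \in \Sigma$. Suppose that $\alpha$ kills all squares. Then $\alpha$ is the sum of a $\Sigma$-invariant spreadable form and a decomposable form, both with denominators dividing $qp^d$.

The condition on squares holds automatically if $p$ is odd, if some part has odd size, or if $d = 2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{torsion}, the restriction of $\alpha$ to $\mathcal{P}$ factors through the torsion-free quotient of $\mathcal{P}_\Sigma$. So it lifts to a $\Sigma$-invariant homomorphism $\mathcal{P} \to q^{-1}\Z$. Extend this to a $q^{-1}\Z$-valued form, which is possible as $\mathcal{P}$ is a direct summand, and average the extension over $\Sigma$. The average is invariant and agrees with $\alpha$ on $\mathcal{P}$ modulo 1. The same is true of its $p$-primary part modulo 1, whose denominator divides $qp^d$. The difference is decomposable by Lemma~\ref{lyndon}(i).

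For odd $p$, the value of $\alpha$ at a square is killed by both 2 and $q$. If a part has odd size, there are no squares. If $d = 2$ and $\Sigma = S_2$, then $\mathcal{P}$ has a basis consisting of the elements $(\{1,2\}) - (\{1\},\{2\})$ and $(\{1,2\}) - (\{2\},\{1\})$, with all colourings. The group permutes this basis, so $\mathcal{P}_\Sigma$ is torsion-free.
\end{proof}

Two forms on $(\Z/q\Z)^n$, or on its covers, are \emph{close} if their difference has small partition rank after passing to a cover.

\begin{proposition}\label{symmetrize}
Let $\alpha$ be a form of order $d \geq 2$ on $(\Z/q\Z)^n$ that is close to $\alpha^\sigma$ for all $\sigma \in \Sigma$. Then $\alpha$ is close to a $\Sigma$-invariant form in each of the following cases:
\begin{itemize}
\item[(a)] $p$ is odd, or some part has odd size, or $d = 2$;
\item[(b)] $\Sigma = S_d$, and $\alpha$ is close to a form $\alpha'$ that is invariant under some involution $\tau$ without fixed points.
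\end{itemize}
\end{proposition}

\begin{proof}
Pass to a cover on which all the given decompositions hold. Consider the system consisting of $\alpha$, the factors of all $\alpha - \alpha^\sigma$ and, in case (b), $\alpha'$ and the factors of $\alpha - \alpha'$. Take a model over a group of small rank $w$, with $\alpha = \alpha_0A$. The forms $\alpha_0 - \alpha_0^\sigma$ are decomposable.

In case (b), every square is equivalent under $S_d$ to one of the shape $[\xi,\tau\xi] = \xi\cdot\tau\xi - \tau(\xi\cdot\tau\xi)$. This element is primitive, and is killed by the $\tau$-invariant form $\alpha_0'$. Since $\alpha_0 - \alpha_0'$ is decomposable, it is killed by $\alpha_0$.

So Proposition~\ref{spreadsym} applies in both cases. It writes $\alpha_0$ as an invariant form plus $O(w^d)$ products. Lift $A$ to a homomorphism $\Z^n \to (\Z^w)^N$ and pull this decomposition back.
\end{proof}

\section{Polynomial families of forms}

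This section is only needed for $p = 2$. Its aim is to symmetrize all members of a polynomial family of forms so that the result is again a polynomial family. We begin with two lemmas about bounded alphabets. There are only $O(1)$ spreadable forms of a given order over such an alphabet, so the constants may be chosen uniformly.

\begin{lemma}\label{lowrank}
Let $\beta$ be a spreadable form of order $l \geq 2$ over $W = (\Z/q\Z)^w$, where $w = O(1)$. There is $C = O(1)$ with the following property. If $\beta^{(N)}$ has partition rank at most $r$ for some $N \geq C(r+1)$, then $\beta$ is decomposable.
\end{lemma}

\begin{proof}
View $\beta$ as a spreadable polynomial of degree at most $l$ over $W^l$. Since $\bias\beta^{(N)} \geq q^{-2^lr}$, Lemma~\ref{dich} shows that, for large $C$, it is a function of $O(1)$ spreadable polynomials of lower degree. So, for every $N'$, the function $\e(\beta^{(N')})$ has correlation $\Omega(1)$ with the phase of a polynomial of degree at most $l-1$. Such a polynomial is a sum of terms that each omit one of the $l$ variables. By Lemmas~\ref{box}(ii) and~\ref{prank}, $\beta^{(N')}$ has partition rank $O(1)$ for all $N'$.

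Take $N'$ large. By Ramsey's theorem, the factors are spreadable on some $l$ positions. Every pattern occurs on these positions, so $\beta$ is decomposable.
\end{proof}

\begin{lemma}\label{stable}
Let $\beta$ be as in Lemma~\ref{lowrank}, with $l$ even. There is $C = O(1)$ with the following property. Suppose that, for some $N \geq (r+2)^C$, the form $\beta^{(N)}$ differs from a symmetric form $S$ by a form of partition rank at most $r$. Then, after passing to a cover, $\beta$ is the sum of a symmetric spreadable form and a decomposable form.
\end{lemma}

\begin{proof}
By Lemma~\ref{lowrank}, each $\beta - \beta^\sigma$ is decomposable. In view of Proposition~\ref{spreadsym}, we may assume that $l \geq 4$, and we need to show that $\beta$ kills squares. Let $\tau$ exchange $I = [l/2]$ with its complement, preserving the order. By Lemma~\ref{lyndon}(i),
\begin{equation}\label{aligned}
\beta - \beta^\tau = \sum_{\omega, \omega'} c_{\omega\omega'}M_\omega(x_I)M_{\omega'}(x_{I^c}) + (\text{products whose split is not } \{I, I^c\}),
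\end{equation}
where $\omega, \omega'$ are Lyndon patterns on $l/2$ variables and $c_{\omega\omega'} \in q^{-1}\Z/\Z$. For $\xi \in \mathcal{P}(I)$, Lemma~\ref{lyndon}(ii) gives
\begin{equation}\label{squarevalue}
\beta([\xi,\tau\xi]) = (\beta - \beta^\tau)(\xi\cdot\tau\xi) = \sum_{\omega,\omega'} c_{\omega\omega'}t_\omega t_{\omega'}, \qquad t_\omega = M_\omega(\xi).
\end{equation}
The left side is additive in $\xi$, because $\beta$ is $\tau$-invariant on $\mathcal{P}$. The vector $t$ ranges over all integer vectors. So the quadratic expression in~\eqref{squarevalue} equals $\sum_\omega c_{\omega\omega}t_\omega$ for every integer vector $t$. Put $\rho = \sum_\omega c_{\omega\omega}M_\omega$, so that $\beta([\xi,\tau\xi]) = \rho(\xi)$.

Now regard $W^N$ as a group in its own right. Consider the system on it consisting of $\beta^{(N)}$, $S$, the factors of $\beta^{(N)} - S$, and the forms $M_\omega/q$ in at most $l$ variables. Take a model of this system over a new alphabet, of rank $(r+2)^{O(1)}$. We indicate its entries by the subscript 0.

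The model inherits~\eqref{aligned}. The same computation therefore gives $\beta_0([\xi,\tau\xi]) = \rho_0(\xi)$ for all primitive $\xi$ over the new alphabet. But $\beta_0$ is symmetric plus decomposable, so the left side vanishes. By Lemma~\ref{lyndon}(i), $\rho_0$ is decomposable. Hence its restriction $\rho^{(N)}$ has partition rank $(r+2)^{O(1)}$. For large $C$, Lemma~\ref{lowrank} shows that $\rho$ is decomposable. So $\rho$ kills $\mathcal{P}(I)$, as required.
\end{proof}

\begin{proposition}[Polynomial selection]\label{select}
Let $V = (\Z/q\Z)^n$ and let $l \geq 2$ be even. Let $\beta : V \times V^l \to \T$ be a polynomial of degree at most $d$ such that each $\beta_h = \beta(h; \cdot)$ is a form. Let $Z$ be a group of forms with $L^{O(1)}$ generators. Suppose that each $\beta_h$ is the sum of a symmetric form, an element of $Z$ and a form of small partition rank.

Then, after passing to a cover, there are a polynomial $S(h;y)$ of degree $O(1)$, a form $b$ and a dense set $H$ with the following properties. Every $S_h$ is a symmetric form, and $\beta_h - S_h - b$ has small partition rank for all $h \in H$.
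\end{proposition}

\begin{proof}
Let $r = L^{O(1)}$ bound the partition ranks in the hypothesis. Take a $u$-model of the system consisting of $\beta$ and the generators of $Z$, where $u = (r+2)^{C'}$ for a large constant $C'$. Its alphabet has small rank. Split the alphabet into cyclic groups. By Fact~\ref{polyfacts}(v), the model of $\beta$ is an integer combination of $L^{O(1)}$ pull-backs of its restrictions to subalphabets $W$ of rank at most $d$.

Fix one such $W$, and denote the restricted model again by $\beta$ and $Z$. Restrictions inherit the hypothesis. So the hypothesis holds on $W^N$, with the same $r$, for all $N \leq u/d$.

Let $\mathcal{G}$ be the group of classes of $\sim_d$ over $W$, and write $[h]$ for the class of a word $h$. This group has order $O(1)$. By Lemma~\ref{context}, if all the $y_i$ vanish along a subword of $h$, then that subword may be replaced by any equivalent word without changing $\beta(h;y)$.

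For each $(\gamma, a) \in \mathcal{G} \times W$, place the letter $a$ between words of classes $\gamma$ and $(\gamma[a])^{-1}$, and \emph{mark} its position. Concatenating these gives a word $E$, of trivial class and bounded length, with one marked position for each pair $(\gamma, a)$. For $g \in \mathcal{G}$, let $h^{N,g}$ consist of $N$ copies of $E$ followed by a fixed word of class $g$.

Let $W^* = W^{\mathcal{G}\times W}$. Identify $(W^*)^N$ with the vectors supported on the marked positions of $h^{N,g}$, and let $\beta^*_g$ be the restriction of $\beta(h^{N,g}; \cdot)$ to these vectors. It is spreadable over $W^*$, since $E$ has trivial class. Each $b \in Z$ similarly restricts to a spreadable form $b^*$.

For $h \in W^N$, define $A_h : W^N \to (W^*)^N$ as follows. It puts the $i$th letter of $y$ at the position marked by $([h_1\dots h_{i-1}], h_i)$ in the $i$th copy of $E$. In $h^{N,[h]}$, the subwords before, between and after the positions used by $A_h$ all have trivial class. Deleting them shows that, for every $N$,
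\begin{equation}\label{states}
\beta_h = \beta^*_{[h]}A_h, \qquad b = b^*A_h.
\end{equation}

Apply the hypothesis at $h^{N,g}$, with $N = (r+2)^C$; this is allowed if $C'$ is large. It gives $b_g \in Z$ such that $\beta_g^* - b_g^*$ satisfies the assumption of Lemma~\ref{stable}, once we pull back to a free alphabet. So, on a cover, $\beta^*_g - b_g^*$ is a symmetric spreadable form $S_g^*$ plus $O(1)$ products.

The map $A_h$ lifts to the cover by the same rule. By~\eqref{states}, the form $\beta_h - b_g - S^*_gA_h$ has partition rank $O(1)$ for all words $h$ of class $g$, of any length. Each coefficient of $S_g^*A_h$ depends on at most $l$ letters of $h$ and at most $l$ classes of prefixes of $h$. Each class is determined by $O(1)$ polynomials of degree at most $d$. By Fact~\ref{polyfacts}(i) and (iv), $S^*_gA_h$ is a polynomial family of bounded degree.

Finally, pull back to $V$. By the pigeonhole principle, there is a dense set $H$ of $h \in V$ on which the class $g$ is constant for each of the $L^{O(1)}$ subalphabets. Use these classes, and sum over the subalphabets.
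\end{proof}

\chap{Chapter 3: Inverse theory for the $\U^k$ norm}

\section{Abelian 2-groups}

In this section, $q$ is a power of 2 and $d \geq 4$ is even. Let $V = (\Z/q\Z)^n$, and put $l = d-2$. We keep the name $V$ when passing to covers.

For a function $g$ on $V \times V$, let $\N'(g, \alpha)$ be the twisted norm in which $\iota_1, \iota_2$ are the inclusion of the first summand and $\iota_3, \dots, \iota_d$ are the inclusion of the second. Suppose that $g(h,x) = 1_H(h)\e(Q_h(x))$, where each $Q_h$ has degree at most $l$, and put $\gamma_h = \D^lQ_h$. Then
\begin{equation}\label{nprime}
\N'(g,\alpha) = \ex_{h,a,b} 1(h, h+a, h+b, h+a+b \in H)\,\bias\big(\Delta_a\Delta_b\gamma_h - \alpha(a,b,\cdot)\big),
\end{equation}
where the derivatives are taken in $h$. All terms of this average are non-negative.

\begin{lemma}\label{young}
Suppose that $\N'(\e(\Theta), \alpha) \gtrsim 1$ for a polynomial $\Theta$ of degree $O(1)$ on $V \times V$. Then $\alpha$ is close to a form invariant under $S_2 \times S_{d-2}$.
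\end{lemma}

\begin{proof}
Let $\Theta$ have degree at most $D$. If $D \leq d$, then $\N'(\e(\Theta),\alpha) = \bias(T - \alpha)$, where $T$ is the restriction of $\D^d\Theta$ to two variables in the first summand and $l$ in the second. This form is invariant under $S_2 \times S_{d-2}$, and Lemma~\ref{prank} finishes the proof.

Let $D > d$. Integrating $\D^D\Theta$ by Fact~\ref{polyfacts}(vi), we write $\Theta$, on a cover, as $\sum_i \Theta_i$ plus a polynomial of lower degree. Here $\Theta_i$ collects the terms of degree $i$ in the first summand and $D-i$ in the second. If $i < 2$ or $D - i < l$, then $\Theta_i$ is killed by the derivatives in $\N'$, and we discard it.

For each remaining $i$, apply the Cauchy--Schwarz inequality $D-d$ times to introduce further derivatives in the base point. These remove $\alpha$. It follows that the restriction of $\D^D\Theta$ to $i$ variables in the first summand and $D-i$ in the second has bias $\gtrsim 1$. So, after the discarding, $\D^D\Theta$ has small partition rank, and $\|\e(\Theta)\|_{\U^D} \gtrsim 1$.

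By Theorem~\ref{rank} and Fourier expansion, $\e(\Theta)$ is a linear combination of phases of degree at most $D-1$, with coefficients of total size $\exp(L^{O(1)})$. By Lemma~\ref{box}(i), one of these phases satisfies the hypothesis. Use induction on $D$.
\end{proof}

\begin{proposition}\label{two}
Assume Theorem~\ref{main} for $k = d-1$ and all exponents. If $f : V \to \mathbb{D}$ and $\N(f, \alpha) \gtrsim 1$, then $\alpha$ is close to a symmetric form.
\end{proposition}

\begin{proof}
By Lemma~\ref{symm}, $\alpha$ is close to all its permutations. The group $S_2 \times S_{d-2}$ contains an involution without fixed points. So, by Proposition~\ref{symmetrize}(b), it suffices to show that $\alpha$ is close to a form invariant under this group.

Proposition~\ref{symmetrize}(a) gives two forms close to $\alpha$. The first, $\alpha_1$, is symmetric in the last $d-1$ variables. The second, $\alpha_2$, is symmetric in the first two variables. By Fact~\ref{polyfacts}(vi), on a cover there are polynomials $P(h,x)$ and $B(h;y)$ such that
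\begin{itemize}
\item $P$ is additive in $h$, has degree at most $d-1$ in $x$, and $\D^{d-1}P(h,\cdot) = \alpha_1(h,\cdot)$;
\item $B$ is a form in $y \in V^l$, is quadratic in $h$, and $\Delta_a\Delta_bB_h = \alpha_2(a,b,\cdot)$.
\end{itemize}

\noindent\textbf{Applying the induction hypothesis.} By Lemma~\ref{box}(iii),
\[\ex_h\|\partial_hf\,\e(-P(h,\cdot))\|_{\U^{d-1}}^{2^{d-1}} = \N(f,\alpha_1) \gtrsim 1.\]
Hence, for $h$ in a dense set $H$, the function $\partial_hf$ has correlation $\gtrsim 1$ with $\e(\chi_h)$, where $\chi_h = P(h,\cdot) + Q_h$ and $Q_h$ has degree at most $l$. Let $\gamma_h = \D^lQ_h$, which is a symmetric form.

Apply Lemma~\ref{quad}. In the polynomial appearing there, the terms involving $P$ add up to $P(b,x-a) - P(b,x)$. So that polynomial has degree at most $l$, and its $l$th derivative is $\Delta_a\Delta_b\gamma_h - \alpha_1(b,a,\cdot)$. The uniformity norms dominate the mean. By~\eqref{nprime}, the function $g(h,x) = 1_H(h)\e(Q_h(x))$ therefore satisfies $\N'(g,\alpha_1) \gtrsim 1$. Lemma~\ref{box}(iii) then gives $\N'(g,\alpha_2) \gtrsim 1$.

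\medskip\noindent\textbf{Obtaining a polynomial family.} For $h \in H$ and $y' \in V^{l-1}$, let $\phi(h,y') = (\gamma_h - B_h)(y',\cdot) \in \hat V$. By~\eqref{nprime} for $\alpha_2$, the map $\phi(\cdot, y')$ respects a dense set of additive quadruples for a dense set of $y'$. The map $\phi$ is additive in each coordinate of $y'$. By Lemma~\ref{affine} and Proposition~\ref{multim}, it agrees with a multiaffine map on a dense set.

Use Lemma~\ref{box}(ii) to discard the terms that omit a coordinate of $y$. We obtain a family of forms $\Lambda_h$, affine in $h$, such that $\ex_h1_H(h)\bias(\gamma_h - B_h - \Lambda_h) \gtrsim 1$. Put $\beta = B + \Lambda$. By Lemma~\ref{prank}, $\beta_h - \gamma_h$ has small partition rank for all $h$ in a dense set $H'$.

\medskip\noindent\textbf{Passing from a dense set to all $h$.} Consider a small partition rank decomposition of $\alpha_2 - \alpha_1$, in the variables $(a,b,y)$. Its products are of three kinds:
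\begin{itemize}
\item both factors involve coordinates of $y$;
\item one factor involves only $a$, or only $b$;
\item one factor involves exactly $a$ and $b$.
\end{itemize}
Let $V_1$ be the dense subgroup on which the one-variable factors of the second kind vanish. Let $Z$ be generated by the forms in $y$ that occur in products of the third kind. Call a form of order $l$ \emph{good} if it is the sum of a symmetric form, an element of $Z$ and a form of small partition rank. Since $\alpha_1(a,b,\cdot)$ is symmetric, $\alpha_2(a,b,\cdot)$ is good for all $a,b \in V_1$.

Choose $h_0 \in H'$ so that $X = (H' - h_0) \cap V_1$ is dense, and put $\beta'_h = \beta_{h_0+h} - \beta_{h_0}$. Then $\beta'_h$ is good for $h \in X$, and
\[\beta'_{a+b} = \beta'_a + \beta'_b + \alpha_2(a,b,\cdot).\]
So $\beta'_h$ is good for all $h \in 2X - 2X$. By Lemma~\ref{affine}, this set contains the image of a projection $\pi$ whose kernel has small rank. Thus $\beta'_{\pi h}$ is good for every $h \in V$. Its second derivative in $h$ is $\alpha_3(a,b,y) = \alpha_2(\pi a, \pi b, y)$, which is close to $\alpha$.

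\medskip\noindent\textbf{Selecting and integrating.} Apply Proposition~\ref{select} to the family $\beta'_{\pi h}$. It gives a polynomial family of symmetric forms $S_h$ and a dense set $H''$. Whenever $h, h+a, h+b, h+a+b \in H''$, the form $\Delta_a\Delta_bS_h - \alpha_3(a,b,\cdot)$ has small partition rank, and hence bias $\gtrsim 1$. Such triples $(h,a,b)$ form a dense set.

By Fact~\ref{polyfacts}(vi), on a cover there is a polynomial $\Theta(h,x)$ of bounded degree, of degree at most $l$ in $x$, with $\D^l\Theta(h,\cdot) = S_h$. By~\eqref{nprime}, $\N'(\e(\Theta),\alpha_3) \gtrsim 1$. Lemma~\ref{young} completes the proof.
\end{proof}

\section{Proof of the inverse theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $k = d+1$ and $L = 2 + \log c^{-1}$. We use induction on $d$, for all exponents simultaneously. The cases $d \leq 1$ are classical, so let $d \geq 2$.

\begin{lemma}\label{weak}
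Under the induction hypothesis, any $F : G \to \mathbb{D}$ with $\|F\|_{\U^{d+1}} \gtrsim 1$ has correlation $\gtrsim 1$ with the phase of a polynomial of degree $O(1)$ on $G$.
\end{lemma}

\begin{proof}
Pull $F$ back along a surjection from $V = (\Z/m\Z)^n$. By Proposition~\ref{findalpha}, $\N(F,\alpha) \gtrsim 1$ for some form $\alpha$ of order $d$. Write $\alpha = \sum_p\alpha_p$, with $\alpha_p$ a form on the Sylow subgroup $V_p$. By Lemma~\ref{box}(iv), for each $p$ the restriction $F_p$ of $F$ to some coset of $V_p$ satisfies $\N(F_p,\alpha_p) \gtrsim 1$.

Each $\alpha_p$ is close to a symmetric form. If $p = 2$ and $d \geq 4$ is even, this is Proposition~\ref{two}. Otherwise, it follows from Lemma~\ref{symm} and Proposition~\ref{symmetrize}(a). So, on a cover, $\alpha$ differs from a symmetric form $S$ by a form of small partition rank.

By Fact~\ref{polyfacts}(vi), on a further cover $\tilde V$ we have $S = \D^dP$ for a polynomial $P$ of degree at most $d$. Lemma~\ref{box}(iii) gives
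\[\|F\e(-P)\|_{\U^d(\tilde V)}^{2^d} = \N(F,S) \gtrsim 1.\]
By the induction hypothesis, $F$ has correlation $\gtrsim 1$ with $\e(P')$ for some polynomial $P'$ of degree at most $d$ on $\tilde V$.

Let $s : G \to \tilde V$ be a section of bounded degree, from Fact~\ref{polyfacts}(iv). Every element of $\tilde V$ is uniquely $s(x) + t$, with $x \in G$ and $t$ in the kernel of $\tilde V \to G$. By averaging over $t$, the function $F$ has correlation $\gtrsim 1$ on $G$ with $\e(P'(s(x)+t))$ for some $t$.
\end{proof}

\noindent\textbf{Reducing the degree.} Let $\mathcal{C}$ denote complex conjugation, and write $\langle g, g'\rangle = \ex g\overline{g'}$. Consider the dual function
\[F(x) = \ex_{h \in G^{d+1}}\prod_{\omega \in \{0,1\}^{d+1}\setminus\{0\}}\mathcal{C}^{|\omega|+1}f(x + \omega\cdot h).\]
Then $\langle f,F\rangle = \|f\|_{\U^{d+1}}^{2^{d+1}}$. The Gowers--Cauchy--Schwarz inequality gives $|\langle g,F\rangle| \leq \|g\|_{\U^{d+1}}$ for every $g$. Hence $\|F\|_{\U^{d+1}} \geq \|F\|_{L^2}^2 \gtrsim 1$. By Lemma~\ref{weak}, $|\langle\e(P),F\rangle| \gtrsim 1$ for some $P$ of degree at most $D = O(1)$.

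Suppose that $D > d$. Then
\[\|\e(P)\|_{\U^D} \geq \|\e(P)\|_{\U^{d+1}} \geq |\langle\e(P),F\rangle| \gtrsim 1.\]
By Theorem~\ref{rank}, $P$ is a function of $L^{O(1)}$ polynomials of degree at most $D-1$. We may normalize them to take values in $m^{-D}\Z/\Z$. Expanding $\e(P)$ in characters, we find a polynomial of degree at most $D-1$ whose phase has correlation $\gtrsim 1$ with $F$. After $O(1)$ such steps, we may assume that $P$ has degree at most $d$.

\medskip\noindent\textbf{Returning to $f$.} Put $f' = f\e(-P)$. The alternating sum of $P$ over a $(d+1)$-cube vanishes, so
\[\langle\e(P),F\rangle = \ex_{x,h}\prod_{\omega \neq 0}\mathcal{C}^{|\omega|}f'(x+\omega\cdot h).\]
Replace $x$ by $x + t_2 + \dots + t_{d+1}$, replace $h_i$ by $h_i - t_i$ for $i \geq 2$, and average over the $t_i$. The vertex $\omega = (1,0,\dots,0)$ is shifted by $t_2 + \dots + t_{d+1}$. Every other non-zero vertex has $\omega_i = 1$ for some $i \geq 2$, and is independent of that $t_i$. Lemma~\ref{box}(ii), with the zero form, gives $\|f'\|_{\U^d} \gtrsim 1$.

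By the induction hypothesis, $f'$ has correlation $\gtrsim 1$ with $\e(Q)$ for some $Q$ of degree at most $d-1$. The polynomial $P + Q$ has the required properties.
\end{proof}

\end{document}
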